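# The c = 1 barrier for conformal restriction and the classification of Kontsevich–Suhov measures on intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Suhov showed that chordal SLE$_\kappa$, $0<\kappa\le4$, gives a locally conformally covariant assignment of measures on intervals, with parameters $(c,h)=(c_\kappa,h_\kappa)$. We prove that, up to a scalar, these are the only such assignments for any $(c,h)\in\mathbb R^2$. Earlier uniqueness theorems assume $c\le1$ and finite total mass. We show that both assumptions follow from the axioms. We also prove that there is no Malliavin–Kontsevich–Suhov loop measure with $c>1$, under the usual finiteness condition.

## 1. Introduction

### 1.1 Definitions

Let $m$ be the Brownian loop measure [LW]. Write $\Lambda(K,A)$ for the $m$-mass of loops in the upper half-plane $\mathbb H$ that meet both $K$ and $A$.

Let $\mathcal K$ be the set of closed, connected, unbounded $K\subset\overline{\mathbb H}$ with $K\cap\mathbb R=\{0\}$. We give it the spherical Hausdorff topology and its Borel σ-algebra. Let $\mathcal X\subset\mathcal K$ consist of the simple curves from $0$ to $\infty$.

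A *hull* is a compact set $A=\overline{A\cap\mathbb H}$ such that $0\notin A$ and $\mathbb H\setminus A$ is simply connected. Let $\Phi_A:\mathbb H\setminus A\to\mathbb H$ be the conformal map with $\Phi_A(0)=0$ and $\Phi_A(z)\sim z$ at $\infty$.

A dilation-invariant measure $\nu$ on $\mathcal K$ is a **$(c,h)$-measure** if, for every hull $A$,
$$
\nu_A:=\Phi_A'(0)^h\,(\Phi_A^{-1})_*\nu=\mathbf 1_{K\cap A=\emptyset}\;e^{\frac c2\Lambda(K,A)}\,\nu. \tag{R}
$$
We allow $\nu$ to be infinite and assume only that
$$
\nu(K\cap A_0=\emptyset)<\infty\quad\text{for some hull }A_0. \tag{F}
$$

By [KS, Lemma 4.1], the $(c,h)$-LCC (locally conformally covariant) assignments $(\Sigma,x,y)\mapsto\boldsymbol\lambda_{\Sigma,x,y}$ correspond bijectively to the locally finite $(c,h)$-measures on $\mathcal X$ that are invariant under $z\mapsto-\bar z$. Section 2 recalls why their determinant-line formula is (R), and shows that local finiteness implies (F). Put
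$$
c_\kappa=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},\qquad h_\kappa=\frac{6-\kappa}{2\kappa}.
$$
The map $\kappa\mapsto c_\kappa$ is a bijection from $(0,4]$ onto $(-\infty,1]$.

For loops, let $\Lambda^*(K_1,K_2)$ be the renormalised mass of planar Brownian loops meeting both sets. It is Möbius invariant [FL]. As in [CG], an **MKS measure** of central charge $c$ is a nonzero measure $\mu$ on Jordan curves in $\mathbb C$ with two properties:

* **(L1)** The measures $\mu_D=\mathbf 1_{\gamma\subset D}\,e^{\frac c2\Lambda^*(\gamma,\partial D)}\mu$ satisfy $\phi_*\mu_D=\mu_{D'}$ for every conformal map $\phi:D\to D'$ between bounded Jordan domains.
* **(L2)** For every bounded $D$ and $\delta>0$, the curves in $D$ of diameter greater than $\delta$ have finite mass.

### 1.2 Previous results

*Intervals.* The main theorem of [KS] states that a nonzero $(c_\kappa,h_\kappa)$-LCC assignment exists for each $\kappa\in(0,4]$. Their Conjecture 2 states that it is unique up to a scalar.

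Uniqueness among *probability* measures satisfying (R) was proved by Lawler, Schramm and Werner [LSW] for $c=0$, by Cai and Gao [CG] for $0<c\le1$, and by Cai [Cai] for $-2\le c<0$. The best result is Xie's [X], which covers all $c\le1$. Together with Qian's construction [Q], it shows that a $(c_\kappa,h)$-probability measure on filled sets exists exactly when $h\ge h_\kappa$.

*Loops.* MKS measures were constructed by Werner [W] for $c=0$, by Benoist and Dubédat [BD] for $c=-2$, by Kemppainen and Werner [KW] for $0<c\le1$, and by Zhan [Z] for all $c\le1$. Baverez and Jego [BJ1] proved uniqueness for all $c\le1$.

All these results assume $c\le1$, which is the range reached by SLE. To my knowledge, it had not been proved in either setting that the axioms exclude $c>1$.

### 1.3 New results

**Theorem 1 (classification).** *Let $(c,h)\in\mathbb R^2$, and let $\nu$ be a nonzero $(c,h)$-measure on $\mathcal X$ satisfying (F). Then $(c,h)=(c_\kappa,h_\kappa)$ for some $\kappa\in(0,4]$, and $\nu$ is a finite multiple of chordal SLE$_\kappa$.*

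*Hence a nonzero $(c,h)$-LCC assignment on intervals exists if and only if $(c,h)=(c_\kappa,h_\kappa)$ with $0<\kappa\le4$, and it is then unique up to a scalar.*

This gives the converse of the main theorem of [KS]. It also proves their Conjecture 2 under its original hypothesis of local finiteness. The case $c>1$ does not require simple curves.

**Theorem 2.** *If $c>1$ and $h\in\mathbb R$, every $(c,h)$-measure on $\mathcal K$ satisfying (F) is zero.*

**Theorem 3.** *There is no MKS measure with $c>1$.*

The new parts of Theorem 1 are Theorem 2 and the finiteness of the total mass (Lemma 6). Once these are known, we identify the measure using Xie's theorem. Theorem 3 uses the standard condition (L2), which is stronger than the local finiteness in [KS]. I do not prove it under local finiteness alone.

Theorem 2 is proved by testing $\nu$ against clusters of a supercritical loop soup. The use of loop soups to analyse (R) comes from [CG]. The proof of Theorem 3 is different. From a hypothetical loop measure we construct an exactly Gaussian log-correlated field. Its large values turn out to be incompatible with the loop enclosing a finite area.

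## 2. Preliminaries

We use the following known results.

* **(P1)** For $\kappa\le4$, chordal SLE$_\kappa$ is a $(c_\kappa,h_\kappa)$-measure on $\mathcal X$ [LSW, La2].
* **(P2)** The number $\Phi_A'(0)\in(0,1]$ decreases as $A$ grows. If $A\subset\{|z-x|\le\delta\}$ with $x\in\mathbb R$, then $|\Phi_A(z)-z|\le6\delta$ on $\mathbb H\setminus A$ ([LSW]; [La1, Corollary 3.44]).
* **(P3)** If $\theta>1/2$, the Poisson soup of intensity $\theta m$ in a Jordan domain almost surely has a single cluster. That is, any two loops are joined by a finite chain of intersecting loops ([SW]; see [Lu] for the normalisation).
* **(P4)** [X, Theorem 1.4.] Let $c=c_\kappa$ with $\kappa\le4$. For each $h$, there is at most one $(c,h)$-probability measure on the sets $K\in\mathcal K$ with $\mathbb C\setminus K$ connected. There is none if $h<h_\kappa$. Uniqueness also holds for one-sided measures, for which $K\cap\mathbb R=(-\infty,0]$ and (R) is required for hulls disjoint from $(-\infty,0]$.
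* **(P5)** Let $\kappa\le4$ and $\rho>0$. The closed region to the left of SLE$_\kappa(\rho)$ with force point $0^-$ is a one-sided measure with $c=c_\kappa$ and $h=(\rho+2)(\rho+6-\kappa)/(4\kappa)$ ([LSW, Du]; see the proof of [X, Theorem 1.5]).

Call $\gamma\in\mathcal X$ *polygonal* if it consists of finitely many segments and a vertical ray. Such curves are dense in $\mathcal X$. A *tube hull* is a hull $A_-\cup A_+$, where $A_\pm$ are disjoint closed Jordan domains and $A_\pm\cap\mathbb R$ is an interval in $\pm(0,\infty)$.

**Lemma 4.** *Every neighbourhood of a polygonal curve $\gamma$ contains $\{K:K\cap A=\emptyset\}$ for some tube hull $A$. Every nonzero $(c,h)$-measure gives such a neighbourhood positive mass.*

*Proof.* Let $U$ be the union of $\{|z|<\eta\}$, $\{|z|>1/\eta\}$ and the $\eta'$-neighbourhood of $\gamma$. For $\eta$ small and then $\eta'$ small, $A=\overline{\mathbb H\setminus U}$ is a tube hull. Any $K\in\mathcal K$ avoiding $A$ lies in $U$ and meets every cross-section of the tube. It is therefore close to $\gamma$.

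The measure $\nu_A$ is nonzero. By (R), it is carried by $\{K\cap A=\emptyset\}$ and is absolutely continuous with respect to $\nu$. ∎

In particular, local finiteness implies (F), and SLE$_\kappa$ has full support in $\mathcal X$.

*The formula of [KS].* For $\alpha=\Phi_A^{-1}$, Kontsevich and Suhov write the density of $\alpha^*\nu$ with respect to $\nu$ as $(q^{\tan}_\alpha)^h\,q^{\det}_\alpha(\gamma)^c$. Here $q_\alpha^{\tan}=1/\alpha'(0)=\Phi_A'(0)$, as in the proof of their Proposition 5. The function $q_\alpha^{\det}$ is continuous and does not depend on $(c,h)$. Comparing their Proposition 6 with (P1) at $\kappa=2$ gives $q^{\det}_\alpha(\gamma)=e^{-\Lambda(\alpha(\gamma),A)/2}$ for SLE$_2$-almost every $\gamma$. By continuity and full support, this holds for every $\gamma$. So their condition is (R) for all real $(c,h)$.

## 3. Proof of Theorem 2

Let $\pi$ be a finite atomless measure on loops, and let $S_0$ be a compact set. Call a finite family of loops *attached* if each member is joined to $S_0$ by a chain of intersecting members. Given a Poisson process of intensity $\pi$, let $S$ be the union of $S_0$ and the maximal attached subfamily.

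**Lemma 5.** *For every closed set $K$ disjoint from $S_0$,*
$$
\mathbb E\Big[\mathbf 1_{K\cap S=\emptyset}\,\exp\pi(\text{loops meeting both }K\text{ and }S)\Big]=1 .
$$

*Proof.* An attached subfamily $\ell_1,\dots,\ell_n$ is maximal exactly when no other loop of the process meets $S_0\cup\ell_1\cup\dots\cup\ell_n$. Write $S$ for this union too. The multivariate Mecke formula gives, for $G\ge0$,
$$
\mathbb E\,G(S)=\sum_{n\ge0}\frac1{n!}\int\mathbf 1_{\rm attached}\,G(S)\,e^{-\pi(\text{loops meeting }S)}\,\pi^{\otimes n}(d\ell_1\cdots d\ell_n). \tag{1}
$$
Apply (1) with $G=1$ to the restriction of $\pi$ to the loops avoiding $K$. The left side is $1$. The right side equals the right side of (1) for $\pi$ itself, with $G$ the function in the lemma. ∎

Now suppose that $c>1$ and that $\nu\ne0$ is a $(c,h)$-measure satisfying (F).

**Step 1: an event of finite positive mass.** Choose $x>0$ with $A_0\subset\{|z|>4x\}$, and a polygonal curve $\gamma_1$ avoiding $A_0$. Choose $\delta>0$ with $6\delta<\min(x,\operatorname{dist}(\gamma_1,A_0))$. Put
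$$
V=\{z\in\mathbb H:|z-x|<\delta\}.
$$
Keep the part of $\gamma_1$ after its last visit to $\{|z|=2x\}$. Join $0$ to it by a simple polygonal path in $\{|z|<2x\}$ that passes through $V$. The resulting curve $\gamma_0$ is at distance greater than $6\delta$ from $A_0$.

Let $S_0\subset\overline V$ be a closed half-disc centred at $x$ and disjoint from $\gamma_0$. The event
$$
E=\{K:\ \operatorname{dist}(K,A_0)>6\delta,\quad K\cap S_0=\emptyset,\quad K\cap V\ne\emptyset\}
$$
is a neighbourhood of $\gamma_0$. By Lemma 4 and (F), $0<\nu(E)<\infty$.

**Step 2: a uniform bound.** Let $S$ be a compact connected set with $S_0\subset S\subset\overline V$. Let $A\subset\overline V$ be the hull for which $\mathbb H\setminus A$ is the unbounded component of $\mathbb H\setminus S$. A set $K\in\mathcal K$ avoids $S$ if and only if it avoids $A$, and in that case $\Lambda(K,S)=\Lambda(K,A)$.

By (P2), if $K\in E$ avoids $A$, then $\Phi_A(K)$ avoids $A_0$. Also $1-\delta^2/x^2=\Phi_{\overline V}'(0)\le\Phi_A'(0)\le1$. So (R) gives
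$$
\int_E\mathbf 1_{K\cap S=\emptyset}\,e^{\frac c2\Lambda(K,S)}\,d\nu=\nu_A(E)\le\Phi_A'(0)^h\,\nu(K\cap A_0=\emptyset)\le M, \tag{2}
$$
where $M<\infty$ does not depend on $S$.

**Step 3: a supercritical soup.** Fix $\theta$ with $1/2<\theta<c/2$, and sample a soup of intensity $\theta m$ in $V$. The loops of diameter at least $1/n$ have finite intensity. Let $S_n$ be the set $S$ of Lemma 5 built from these loops. The sets $S_n$ increase with $n$. For $K\in E$, Lemma 5 gives
$$
\mathbb E\big[\mathbf 1_{K\cap S_n=\emptyset}\,e^{\theta\Lambda(K,S_n)}\big]\ge1. \tag{3}
$$

Fix $K\in E$ and a point $z\in K\cap V$. The loops in $V$ that disconnect $z$ from $\infty$ have infinite mass by scale invariance, and they all meet $K$. So almost surely some loop of the soup meets $K$. Likewise some loop meets $S_0$. By (P3), a finite chain joins these two loops. Hence
$$
\mathbb P(K\cap S_n=\emptyset)\longrightarrow0. \tag{4}
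$$

Put $\lambda=2\theta/c\in(0,1)$. Integrate (3) over $E$, then apply Hölder's inequality and (2):
$$
\nu(E)\le M^{\lambda}\Big(\int_E\mathbb P(K\cap S_n=\emptyset)\,\nu(dK)\Big)^{1-\lambda}.
$$
By (4) and dominated convergence, the right side tends to $0$. This contradicts $\nu(E)>0$. ∎

## 4. Proof of Theorem 1

By Theorem 2, $c\le1$. So $c=c_\kappa$ for a unique $\kappa\in(0,4]$. The next lemma tests $\nu$ against SLE arcs, an idea taken from [X].

**Lemma 6.** *The total mass of $\nu$ is finite.*

*Proof.* By Lemma 4, we may assume that the hull in (F) is a tube hull $A_-\cup A_+$. Choose $0<u<v$ with $A_+\cap\mathbb R\subset(u,v)$. Let $\eta$ be an SLE$_\kappa$ in $\mathbb H$ from $u$ to $v$, and let $B$ be the hull it encloses.

For each $\gamma\in\mathcal X$,
$$
\mathbb E\big[\mathbf 1_{\gamma\cap B=\emptyset}\,e^{\frac c2\Lambda(\gamma,B)}\big]\le1. \tag{5}
$$
To see this, send $(u,v)$ to $(0,\infty)$ by an automorphism of $\mathbb H$. The closed region to the left of $\gamma$ becomes a hull $A'$. By (P1), the expectation equals $\Phi_{A'}'(0)^{h_\kappa}\le1$.

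The event $\mathcal G=\{\eta\cap(A_-\cup A_+)=\emptyset\}$ has positive probability, because SLE has full support. On $\mathcal G$ we have $A_+\subset B$ and $A_-\cap B=\emptyset$. Integrate (5) over the curves avoiding $A_-\cup A_+$ and use (R):
$$
\mathbb E\big[\mathbf 1_{\mathcal G}\,\nu_B(\gamma\cap A_-=\emptyset)\big]\le\nu\big(\gamma\cap(A_-\cup A_+)=\emptyset\big)<\infty .
$$
So there is a realisation of $B$ for which $\nu(\gamma\cap\Phi_B(A_-)=\emptyset)<\infty$.

The set $\Phi_B(A_-)$ is a closed Jordan domain attached to the negative axis. Repeat the argument with an SLE arc whose endpoints are on the negative axis, on the event that it encloses this set. We obtain a hull $B'$ for which $\nu_{B'}$ has finite total mass. That mass is $\Phi_{B'}'(0)^h\,\nu(\mathcal X)$. ∎

Normalise $\nu$ to be a probability measure. By (P4), $h\ge h_\kappa$. The image of $\nu$ under $z\mapsto-\bar z$ is also a $(c,h)$-measure, so by (P4) it equals $\nu$.

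We exclude $h>h_\kappa$ by a symmetry argument modelled on [LSW]. If $h>h_\kappa$, then $h=(\rho+2)(\rho+6-\kappa)/(4\kappa)$ for some $\rho>0$. The closed region to the left of $\gamma$ satisfies one-sided restriction with parameters $(c,h)$. By (P4) and (P5), $\gamma$ is an SLE$_\kappa(\rho)$ with force point $0^-$. Its driving function $W$ and force point $O\le W$ satisfy
$$
W_1=\sqrt\kappa\,B_1+\rho\int_0^1\frac{ds}{W_s-O_s}>\sqrt\kappa\,B_1,
$$
where $B$ is a standard Brownian motion. Hence $\mathbb E\arctan W_1>0$. But reflection symmetry makes $W_1$ and $-W_1$ equal in law, a contradiction.

Therefore $h=h_\kappa$, and $\nu$ is SLE$_\kappa$ by (P1) and (P4). The statement about assignments follows from [KS, Theorem 1 and Lemma 4.1]. ∎

## 5. Proof of Theorem 3

Suppose that $\mu$ is an MKS measure with $c>1$. Put $\hat c=26-c<25$.

### 5.1 The shape of the loop

By (L1) and the invariance of $\Lambda^*$, the measure $\mu$ is invariant under translations, rotations and dilations. Every Jordan curve surrounds a rational point, so the curves surrounding $0$ have positive mass. Restrict $\mu$ to these curves and push it forward by $z\mapsto1/z$. From now on $\mu$ denotes this measure. It satisfies (L1) for conformal maps fixing $\infty$ between Jordan domains that contain $\infty$ and whose closures omit $0$.

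Write the Riemann map from the unit disc onto the inside of $\gamma$ as
$$
F=rf,\qquad r>0,\qquad f(w)=w+a_1w^2+a_2w^3+\cdots.
$$
Each $a_n$ is bounded uniformly in $\gamma$. By Koebe's theorem and (L2), $\mu(1\le r\le2)<\infty$. By dilation invariance, after multiplying $\mu$ by a constant,
$$
\mu=\frac{dr}r\otimes\mathbb P(df)
$$
for a rotation-invariant probability measure $\mathbb P$.

Let $\mathcal P=\mathbb C[a_1,a_2,\dots]$, graded by $\deg a_n=n$. Put $\langle u,v\rangle=\mathbb E[u\bar v]$. Polynomials of different degrees are orthogonal, by rotation invariance.

We specify a derivation of $\mathcal P$ by its coefficientwise action on $f$. Define
$$
\begin{aligned}
Nf&=wf'-f, & L_kf&=w^{k+1}f'\quad(k\ge1),\\
T_1f&=f'-1-2a_1f, & T_2f&=\frac{f'}w-\frac1f-3a_1+(a_1^2-4a_2)f .
\end{aligned}
$$
Here $N$ is the degree operator, $L_k$ lowers the degree by $k$, and $T_k$ raises it by $k$. Set
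$$
L_{-1}=T_1+2a_1,\qquad L_{-2}=T_2+4a_2-a_1^2+\frac{\hat c}2(a_2-a_1^2).
$$
These are the Kirillov–Yuriev operators [KY]. The next lemma says that $\mathbb P$ is unitarising in the sense of Airault and Malliavin [AM]. For $c\le1$, identities of this kind appear in [CP, BJ1, GQW], and the shift from $c$ to $26-c$ appears in [BJ2]. We need the lemma for $c>1$, so we give a proof.

**Lemma 7.** *For $k=1,2$ and $u,v\in\mathcal P$, we have $\langle L_{-k}u,v\rangle=\langle u,L_kv\rangle$.*

*Proof.* Let $\tau\in\mathbb C$, and let $\phi_t$ be the flow of $\tau z^{1-k}\partial_z$. For small real $t$, it is conformal on a neighbourhood of the closure of $D=\{|z|>\varepsilon\}\cup\{\infty\}$. For $\gamma\subset D$, let $F_t$ be the Riemann map of $\phi_t(\gamma)$. We use two deterministic variational formulas.

*(a) Variation of the Riemann map.* Write
$$
\frac{f^{1-k}}{wf'}=\sum_{j\ge-k}b_jw^j,\qquad\sigma=\tau r^{-k}.
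$$
The Schiffer–Goluzin formula [Go, Ch. III, §3], normalised so that $F_t'(0)>0$, gives at $t=0$
$$
\dot F=wF'\Big(\operatorname{Re}(\sigma b_0)+\sigma\sum_{j\ge1}b_jw^j+\sum_{j=1}^k\overline{\sigma b_{-j}}\,w^j\Big).
$$
Equivalently,
$$
\dot r=r\operatorname{Re}(\sigma b_0),\qquad
\dot f=\operatorname{Re}(\sigma b_0)Nf+\sigma wf'\sum_{j\ge1}b_jw^j+\sum_{j=1}^k\overline{\sigma b_{-j}}\,L_jf. \tag{6}
$$

*(b) Variation of the loop mass.* Let $\omega_t=\Lambda^*(\gamma,\partial D)-\Lambda^*(\phi_t\gamma,\phi_t\partial D)$. For $k=1$ it vanishes, because $\phi_t$ is a translation. For $k=2$, with $\mathcal S$ the Schwarzian derivative,
$$
\omega_t=-\frac13\int_0^t\operatorname{Re}\big(\tau\,\mathcal S[F_s^{-1}](0)\big)\,ds. \tag{7}
$$
This is a known formula; see [BJ1, GQW]. For analytic $\gamma$ it combines two facts about the Loewner energy $I^L$. The first is $12\,\omega_t=I^L(\phi_t\gamma)-I^L(\gamma)$ [CW]. The second is $\frac d{dt}I^L(\phi_t\gamma)=-4\operatorname{Re}(\tau\,\mathcal S[F_t^{-1}](0))$ [SuW].

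For general $\gamma$, approximate by the level curves $\gamma_R=F(\{|w|=R\})$ as $R\uparrow1$. The difference $\Lambda^*(\gamma_R,\partial D)-\Lambda^*(\gamma,\partial D)$ is the mass of loops inside $\gamma$ that meet both $\gamma_R$ and $\partial D$. It decreases to $0$, and the same is true after applying $\phi_t$. The right side of (7) converges by Carathéodory's kernel theorem.

Since $\mathcal S[F^{-1}](0)=-6r^{-2}(a_2-a_1^2)$, we obtain for $k=2$
$$
\dot\omega_0=2\operatorname{Re}\big(\sigma(a_2-a_1^2)\big). \tag{8}
$$

*Integration by parts.* Let $H=\chi(r)G$, where $\chi\in C_c^\infty(0,\infty)$ is nonnegative and nonzero, and $G$ is a polynomial in the $a_n$ and $\bar a_n$. Take $\varepsilon$ small compared with $\min\operatorname{supp}\chi$. By (L1), for small $t$,
$$
\int_{\gamma\subset D}H(\phi_t\gamma)\,e^{\frac c2\omega_t}\,d\mu=\int H\,d\mu .
$$
By Koebe's theorem, the integrand vanishes unless $r$ lies in a fixed compact subset of $(0,\infty)$. That set of curves has finite mass. On it, (6) and (7) bound the $t$-derivative uniformly. So we may differentiate under the integral at $t=0$.

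The result is real-linear in $\tau$, so the coefficients of $\tau$ and $\bar\tau$ vanish separately. Let bars denote the conjugate derivations, which act on the $\bar a_n$. Let $Z_k$ be the derivation with $Z_kf=wf'\sum_{j\ge1}b_jw^j$. Take the coefficient of $\tau$ and use $\int r^{-k}\chi'\,dr=k\int r^{-k-1}\chi\,dr$. This gives
$$
\mathbb E\Big[\tfrac12b_0(k+N+\bar N)G+Z_kG+\sum_{j=1}^kb_{-j}\bar L_jG+\tfrac c2\delta_{k2}(a_2-a_1^2)G\Big]=0 .
$$
The polynomial $b_0$ has degree $k$. Rotation invariance therefore gives $\mathbb E[b_0\bar NG]=\mathbb E[b_0(k+N)G]$. Put $U_k=b_0N+Z_k$, so that
$$
U_kf=f^{1-k}-wf'\sum_{j<0}b_jw^j-b_0f .
$$
Then
$$
\mathbb E\Big[U_kG+kb_0G+\sum_{j=1}^kb_{-j}\bar L_jG+\tfrac c2\delta_{k2}(a_2-a_1^2)G\Big]=0. \tag{9}
$$

For $k=1$ we have $b_{-1}=1$, $b_0=-2a_1$ and $U_1=-T_1$. So (9) reads
$$
\mathbb E[\bar L_1G]=\mathbb E[L_{-1}G].
$$
Apply this to $a_1G$, using $T_1a_1=3a_2-2a_1^2$:
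$$
\mathbb E[a_1\bar L_1G]=\mathbb E[a_1T_1G+3a_2G]. \tag{10}
$$

For $k=2$ we have $b_{-2}=1$, $b_{-1}=-3a_1$, $b_0=7a_1^2-4a_2$ and $U_2=3a_1T_1-T_2$. Equations (9) and (10) give
$$
\mathbb E[\bar L_2G]=\mathbb E\Big[T_2G+\big(17a_2-14a_1^2-\tfrac c2(a_2-a_1^2)\big)G\Big]=\mathbb E[L_{-2}G].
$$
The last step uses $17a_2-14a_1^2=4a_2-a_1^2+13(a_2-a_1^2)$. Taking $G=u\bar v$ proves the lemma. ∎

### 5.2 Algebraic consequences

We have $L_1a_1=1$, $L_1a_2=2a_1$, $L_2a_1=0$ and $L_2a_2=1$. Evaluating on $f$ gives
$$
[L_1,T_1]=2N,\quad[L_2,T_1]=3L_1,\quad[L_1,T_2]=3T_1,\quad[L_2,T_2]=4N.
$$
Hence
$$
\begin{aligned}
[L_1,L_{-1}]&=2(N+1), & [L_2,L_{-1}]&=3L_1,\\
[L_1,L_{-2}]&=3L_{-1}, & [L_2,L_{-2}]&=4(N+1)+\hat c/2 .
\end{aligned} \tag{11}
$$
Call $L_{-k_1}\cdots L_{-k_n}1$, with all $k_i\in\{1,2\}$, a *word*. The relations (11), Lemma 7 and $\|1\|=1$ determine all inner products of words.

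**Lemma 8.** *The form $\langle\cdot,\cdot\rangle$ is positive definite, the words span $\mathcal P$, and $\hat c>1$.*

*Proof.* Since $[L_j,L_k]=(j-k)L_{j+k}$ for $j,k\ge1$, a polynomial killed by $L_1$ and $L_2$ is killed by every
$$
L_k=\partial_{a_k}+\sum_{n\ge1}(n+1)a_n\partial_{a_{n+k}},\qquad k\ge1 .
$$
Such a polynomial is constant, as one sees by taking $k$ to be the largest index of a variable in it.

Let $u$ be homogeneous of positive degree, with $\|u\|=0$. For $k=1,2$, Cauchy–Schwarz gives $\|L_ku\|^2=\langle L_{-k}L_ku,u\rangle=0$. By induction on the degree, $L_1u=L_2u=0$, so $u=0$. Thus the form is positive definite.

If instead $u$ is orthogonal to the ranges of $L_{-1}$ and $L_{-2}$, then again $L_1u=L_2u=0$ and $u=0$. By induction on the degree, the words span $\mathcal P$.

The space of degree 3 has dimension three, so its three words form a basis. Hence
$$
u=(L_{-1}^3+2L_{-1}L_{-2}-6L_{-2}L_{-1})1\ne0 .
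$$
The relations (11) give $L_1u=0$, $L_2u=2(1-\hat c)L_{-1}1$ and $\|L_{-1}1\|^2=2$. Therefore
$$
0<\|u\|^2=-6\langle L_{-1}1,L_2u\rangle=24(\hat c-1).\qquad∎
$$

We now have $1<\hat c<25$. So there are **real** numbers $p$ and $q$ with
$$
\hat c=1+12q^2,\qquad0<q<\sqrt2,\qquad p^2+q^2=2. \tag{12}
$$

### 5.3 A Gaussian field

Define
$$
\beta(w)=q\log\frac{wf'(w)}{f(w)}+ip\log\frac{f(w)}w=\sum_{n\ge1}\beta_nw^n,
$$
$$
g(w,z)=\log\frac{1/f(w)-1/f(z)}{1/w-1/z}=\sum_{m,n\ge1}g_{mn}w^mz^n .
$$
Then $\beta_n$ and $g_{mn}$ are homogeneous elements of $\mathcal P$, of degrees $n$ and $m+n$.

Grunsky's inequality [Dur, §4.3] states that $|\sum g_{mn}j_mj_n|\le\sum|j_n|^2/n$ for every finitely supported complex sequence $j$. So, conditionally on $f$, there is a centred complex sequence $(Y_n)$ with jointly Gaussian real and imaginary parts and
$$
\operatorname{Var}\Big(\operatorname{Re}\sum j_nY_n\Bigm|f\Big)=\frac12\Big(\sum\frac{|j_n|^2}n-\operatorname{Re}\sum g_{mn}j_mj_n\Big). \tag{13}
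$$
Put $\varphi_n=\beta_n+Y_n$.

**Proposition 9.** *The $\varphi_n$ are independent, centred, rotation-invariant complex Gaussians with $\mathbb E|\varphi_n|^2=2/n$.*

This is an analogue for $c>1$ of Sheffield's quantum zipper [Sh], which is treated by Virasoro methods in [BJ2]. Here the field contains the extra winding term $-p\arg(f(w)/w)$.

*Proof.* Let $\mathcal F=\mathbb C[x_1,x_2,\dots]$, graded by $\deg x_n=n$. Give it the $L^2$ inner product in which the $x_n$ are independent centred rotation-invariant complex Gaussians with $\mathbb E|x_n|^2=1/n$. The adjoint of $\partial_n=\partial/\partial x_n$ is multiplication by $nx_n$. Consider the Feigin–Fuchs operators
$$
\begin{aligned}
M_1&=\sum_{n\ge1}nx_n\partial_{n+1}+(q+ip)\partial_1,\\
M_2&=\sum_{n\ge1}nx_n\partial_{n+2}+(2q+ip)\partial_2-\tfrac12\partial_1^2,\\
M_{-1}&=\sum_{n\ge1}(n+1)x_{n+1}\partial_n+(q-ip)x_1,\\
M_{-2}&=\sum_{n\ge1}(n+2)x_{n+2}\partial_n+2(2q-ip)x_2-\tfrac12x_1^2 .
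\end{aligned}
$$
Because $p$ and $q$ are real, $M_{-k}$ is the adjoint of $M_k$. With $N$ the degree operator on $\mathcal F$, direct calculation gives
$$
\begin{aligned}
[M_1,M_{-1}]&=2N+q^2+p^2, & [M_2,M_{-1}]&=3M_1,\\
[M_1,M_{-2}]&=3M_{-1}, & [M_2,M_{-2}]&=4N+2(4q^2+p^2)+\tfrac12 .
\end{aligned}
$$
By (12), these are the relations (11). So corresponding words in $\mathcal P$ and $\mathcal F$ have the same inner products. By Lemma 8, sending each word in $\mathcal P$ to the corresponding word in $\mathcal F$ defines a degree-preserving isometry $J:\mathcal P\to\mathcal F$. The two spaces have the same finite dimension in each degree, so $J$ is onto.

Define $\Psi:\mathcal F\to\mathcal P$ by $\Psi\xi=\mathbb E[\xi(\varphi_1,\varphi_2,\dots)\mid f]$. For finitely supported $j$, put $e_j=\exp\sum j_nx_n$. By (13), the generating function of $\Psi$ is
$$
\Psi e_j=\exp\Big(\sum j_n\beta_n-\frac12\sum g_{mn}j_mj_n\Big). \tag{14}
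$$
In particular, $\Psi$ does take values in $\mathcal P$, preserves degrees, and sends $1$ to $1$.

The derivation $L_k$ is the first-order effect of replacing $f(w)$ by $f(w+\epsilon w^{k+1})$. For $k=1,2$, the chain rule gives
$$
\begin{aligned}
L_k\beta&=w^{k+1}\beta'+(kq+ip)w^k,\\
L_kg&=(w^{k+1}\partial_w+z^{k+1}\partial_z)g+\delta_{k2}\,wz .
\end{aligned}
$$
Substituting in (14), and using $\Psi(x_ne_j)=\partial_{j_n}\Psi e_j$, we find
$$
L_k\Psi e_j=\Big(\sum_nnj_{n+k}\,\partial_{j_n}+(kq+ip)j_k-\tfrac12\delta_{k2}j_1^2\Big)\Psi e_j=\Psi M_ke_j .
$$
Thus $L_k\Psi=\Psi M_k$ for $k=1,2$. Moving the operators of a word $u$ across the inner product now gives $\langle u,\Psi\xi\rangle=\langle Ju,\xi\rangle$. So $\Psi=J^{-1}$, and $\Psi$ is an isometry.

The coefficients in (14) are bounded in $f$, so its power series in $j$ converges uniformly in $f$. Therefore
$$
\mathbb E|\Psi e_j|^2=\|e_j\|^2=\exp\sum|j_n|^2/n .
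$$
Using (13) and (14) once more,
$$
\mathbb E\exp\Big(2\operatorname{Re}\sum j_n\varphi_n\Big)=e^{\sum|j_n|^2/n}\;\mathbb E|\Psi e_j|^2=\exp\Big(2\sum|j_n|^2/n\Big).
$$
This is the Laplace transform of the stated Gaussian law. ∎

### 5.4 The contradiction

Let $X(w)=\operatorname{Re}\sum\varphi_nw^n$. By Proposition 9, $X$ is a centred Gaussian field on the disc with covariance $-\log|1-w\bar z|$. For $0<R<1$, put
$$
s=\log\frac1{1-R^2},\qquad I_R(a)=\int_0^{2\pi}e^{aX(Re^{i\vartheta})}\,\frac{d\vartheta}{2\pi},\qquad\psi_R(a)=\frac{\log I_R(a)}s .
$$
We bound $\psi_R(2q)$ from below and from above as $R\uparrow1$.

**Lower bound.** We use the non-degeneracy of subcritical Gaussian multiplicative chaos: for $0<a<\sqrt2$, the variable $e^{-a^2s/2}I_R(a)$ converges in probability to a finite, strictly positive limit ([Ka]; see [CN] for this regularisation). Hence $\psi_R(a)\to a^2/2$ in probability for these $a$.

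The function $\psi_R$ is convex. For $a\ge\sqrt2$, bound $\psi_R(a)$ below by the secant through two points of $(0,\sqrt2)$. Let $R\uparrow1$, and then let both points tend to $\sqrt2$. The limiting line is $\sqrt2\,a-1$. So for every $\epsilon>0$, with probability tending to one,
$$
\psi_R(2q)\ge\psi_*-\epsilon,\qquad
\psi_*=\begin{cases}2q^2,&0<q<1/\sqrt2,\\ 2\sqrt2\,q-1,&1/\sqrt2\le q<\sqrt2 .\end{cases} \tag{15}
$$

**Upper bound.** Condition on $f$, and let $|w|=R$. By (13), $X(w)$ is conditionally Gaussian with mean $\operatorname{Re}\beta(w)$ and variance $\frac12(s-\operatorname{Re}g(w,w))$. Since $g(w,w)=\log(w^2f'/f^2)$,
$$
\mathbb E\big[e^{2qX(w)}\bigm|f\big]=e^{q^2s}\,|f'(w)|^{q^2}\exp\Big(-2pq\arg\frac{f(w)}w\Big).
$$
The map $f$ sends the disc onto a bounded Jordan domain. So $f(w)/w$ extends to a continuous nonvanishing function on the closed disc, and its argument is bounded.

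Write $a_0=1$. Since $nR^{2n-2}\le e^s$ for all $n\ge1$,
$$
\int_0^{2\pi}|f'(Re^{i\vartheta})|^2\,\frac{d\vartheta}{2\pi}=\sum_{n\ge1}n^2|a_{n-1}|^2R^{2n-2}\le\frac{\operatorname{area}f(\mathbb D)}\pi\,e^s .
$$
As $q^2<2$, Jensen's inequality now gives
$$
\mathbb E[I_R(2q)\mid f]\le C_f\,e^{3q^2s/2},
$$
where $C_f<\infty$ does not depend on $R$. Apply Markov's inequality conditionally on $f$, and then dominated convergence. For every $\epsilon>0$, with probability tending to one,
$$
\psi_R(2q)\le\tfrac32q^2+\epsilon. \tag{16}
$$

**Comparison.** If $0<q<1/\sqrt2$, then $\psi_*-\frac32q^2=q^2/2>0$. If $1/\sqrt2\le q<\sqrt2$, then
$$
\psi_*-\tfrac32q^2=\tfrac32\big(\sqrt2-q\big)\Big(q-\tfrac{\sqrt2}3\Big)>0 .
$$
In both cases (15) and (16) are incompatible for small $\epsilon$. This proves Theorem 3. ∎

The gap between the two bounds closes at $q=\sqrt2$, which is $c=1$.
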